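\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\step}[1]{\medskip\noindent\underline{\emph{Step #1:}}\ }

\title[Singular sets on Euclidean space]{Knots, Links and Graphs as Singular Sets of $\Z/2$-Harmonic 1-Forms on Euclidean Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every link and every 4-valent graph in $\R^3$ is isotopic to the singular set of a $\Z/2$ harmonic 1-form of polynomial growth for the Euclidean metric. So is every closed orientable submanifold of codimension 2 in $\R^n$. The forms are nondegenerate, and at the vertices of a graph they are asymptotic to the tetrahedral model of Taubes and Wu.
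\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Analytic Theory}

\section{Introduction}

Divergent sequences of flat $\mathrm{SL}(2;\mathbb C)$ connections have $\Z/2$ harmonic 1-forms as their renormalized limits \cite{T}. The examples on Euclidean space serve as small scale models for these forms and as building blocks in surgery constructions \cite{CHY}. This paper asks which compact sets can be their singular sets. The forms constructed here are exact, so we define their potentials. Throughout, $n\ge3$.

\begin{definition}\label{def}
A $\Z/2$ harmonic function on $\R^n$ with compact singular set is a triple $(Z,\I,f)$ of the following sort.
\begin{itemize}
\item $Z$ is a compact set with finite $(n-2)$-dimensional Hausdorff measure.
\item $\I$ is a real line bundle with fiber metric on $\R^n-Z$ that extends over no ball meeting $Z$.
\item $f$ is a harmonic section of $\I$. The functions $|f|$ and $|df|$ extend by zero over $Z$ as H\"older continuous functions, and $|\nabla df|^2$ is locally integrable.
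\end{itemize}
\end{definition}

The differential $df$ is then a $\Z/2$ harmonic 1-form. The bundle $\I$ is trivial outside a large ball, and we say that $f$ has \emph{polynomial growth} if $f=P+O(|x|^{2-n})$ there for a harmonic polynomial $P$. Where $Z$ is a submanifold, $f$ is \emph{nondegenerate} if
\begin{equation}\label{nondeg}
f=c\re z^{3/2}+o(|z|^{3/2}),\qquad df=c\,d\re z^{3/2}+o(|z|^{1/2})
\end{equation}
locally uniformly. Here $z$ is a complex coordinate on the normal plane, $c>0$, and both depend continuously on the point of $Z$. This is Donaldson's condition \cite{D}.

Few singular sets are known for the Euclidean metric. Taubes and Wu used the symmetries of regular polytopes to construct homogeneous examples on $\R^3$ and $\R^4$ \cite{TW1,TW2}; see also \cite{CH1}. Their singular sets are cones, hence not compact. Yan found examples whose singular sets are ellipsoids \cite{Y}, and Zhou studies those with quadric singular sets \cite{Zh}. Global solutions of the thin obstacle problem give many more shapes \cite{FY}. The compact examples of these kinds all lie in a hyperplane, so in $\R^3$ they are unlinks. Much more is possible when the metric may vary \cite{HMT,CHY,CH2}. The closest result to ours is by Chen, He and Salm \cite{CHS}. They realize every compact codimension 2 submanifold of $\R^n$ with trivial normal bundle, using a metric that is Euclidean only outside a compact set. To our knowledge it has been open whether the Euclidean metric itself allows a knot. We show that it imposes no restriction at all.

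Let $\Sigma\subset\R^n$ be a closed submanifold of codimension 2. A \emph{threefold structure} on $\Sigma$ is a smooth choice, in each normal plane, of three unordered rays at mutual angle $2\pi/3$. These rays sweep out the \emph{walls}. Take $z$ so that the rays form the zero set of $\re z^{3/2}$. Then $\re z^{3/2}$ is a section of a line bundle on the complement of $\Sigma$ in a tubular neighborhood. Call $\Sigma$ \emph{admissible} if, for some threefold structure, this bundle extends to $\R^n-\Sigma$. Lemma~\ref{top} shows that every orientable $\Sigma$ is admissible. It also shows that admissibility is necessary for \eqref{nondeg}, whatever the metric.

\begin{theorem}\label{main}
Let $\Sigma\subset\R^n$ be a closed admissible submanifold of codimension 2, for example any link in $\R^3$. There is a nondegenerate $\Z/2$ harmonic function of polynomial growth on Euclidean $\R^n$ whose singular set is a real analytic submanifold isotopic to $\Sigma$. This submanifold can be taken arbitrarily $C^1$ close to $\Sigma$.
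\end{theorem}

The second theorem uses the tetrahedral model of \cite{TW1}. This is a homogeneous $\Z/2$ harmonic function on $\R^3$ that is singular along the four rays through the vertices of a regular tetrahedron. Section~\ref{models} recalls it. Its degree is denoted by $\alpha$.

\begin{theorem}\label{graph}
Let $\Sigma\subset\R^3$ be a finite, tamely embedded graph whose vertices all have valency 4. Components that are circles are allowed. There is a $\Z/2$ harmonic function $f$ of polynomial growth on Euclidean $\R^3$ whose singular set is isotopic to $\Sigma$. It is nondegenerate along the open edges. At each vertex $p$, it agrees with a rotated and translated multiple of the tetrahedral model up to $O(|x-p|^{\gamma'})$ for some $\gamma'>\alpha$.
\end{theorem}

For instance, the 1-skeleta of the 5-cell, the 8-cell and the 120-cell, drawn in $\R^3$ by stereographic projection, all occur. We have no bound on the degree of $P$, and $df$ may have ordinary zeros away from $Z$.

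The proof faces the same obstacle as \cite{TW1,TW2}. A harmonic section with a prescribed singular set normally behaves like $\re z^{1/2}$, so its differential is unbounded. Taubes and Wu exclude this term with a rotation of odd order about each edge. For order 3, what remains is $\re z^{3/2}$, with three sectors that the rotation permutes. A knot is not an axis of rotation. Near $\Sigma$ we send the three sectors to three legs of a tree and minimize energy among maps to that tree. The symmetric solutions are the local models, and the $z^{1/2}$ terms that the rotation used to forbid are now absorbed by a small motion of the edge. Far from $\Sigma$ we solve a linear problem. A contraction in the supremum norm joins the two, so no Nash--Moser theorem is needed.

Several ingredients come from elsewhere. The plan of a stable local solution followed by Runge approximation is that of Enciso and Peralta-Salas \cite{EP}. The joining step is a version of Schwarz's alternating method. The relation between $\Z/2$ harmonic 1-forms and maps to trees is developed in \cite{HWZ}. Lemma~\ref{clean} is a form of results in \cite{GS,CL}. Regularity along edges is known from \cite{KW,OV}, regularity at tetrahedral points is the subject of \cite{TJ}, and the rigidity of the tetrahedral model is studied in \cite{CH1}. Section~\ref{reg} gives a direct proof of the perturbative statement that we need, by the usual linearization. The new step is Proposition~\ref{runge}. Part II verifies the facts about symmetry and line bundles that Part I uses.

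\section{Two-Valued Functions from Maps to a Tree}

Let $Y$ be the metric tree made of four half-lines, its \emph{legs}, joined at a point $o$. Write $d$ for its metric and $|y|$ for $d(y,o)$. Let $y_i$ be the function equal to $|y|$ on the $i$th leg and to zero elsewhere. A \emph{line} is an isometric embedding $\iota:\R\to Y$ with $\iota(0)=o$. A map to $Y$ is \emph{harmonic} if it is locally Lipschitz and minimizes energy on all small balls. We use these standard facts from \cite[\S\S1--2]{GS} and \cite{Se}.
\begin{itemize}
\item On a bounded smooth domain, Lipschitz boundary values have a harmonic extension that is continuous up to the boundary.
\item A map $\iota\circ h$ is harmonic if and only if the function $h$ is.
\item If $u$ is harmonic, then its composition with the convex function $b_i(y)=|y|-2y_i$ is subharmonic.
\end{itemize}

\begin{lemma}\label{sub}
If $u$ and $u'$ are harmonic, then $d(u,u')$ is subharmonic.
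\end{lemma}

\begin{proof}
It is enough to check this near a point where $d(u,u')>0$. After exchanging the maps if necessary, there is an $i$ with $u_i>u'_i$ near that point. There $u_i$ is harmonic and $d(u,u')=u_i+b_i\circ u'$.
\end{proof}

In particular the harmonic extension is unique. The word ``map'' will also cover sections of a flat bundle with fiber $Y$ whose transition functions permute the legs. The Dirichlet problem for these is solved on a finite cover that trivializes the bundle; the solution descends by uniqueness.

Call a harmonic map $u$ \emph{tame} at $x$ if $u=\iota\circ h$ near $x$, with $h(x)$ and $dh(x)$ not both zero. Let $Z(u)$ be the set where $u$ is not tame. The local functions $h$ are determined up to sign by $|h|=|u|$. They therefore define a line bundle $\I_u$ on the complement of $Z(u)$ and a harmonic section $f_u$ of it. The next lemma identifies the maps near a tame map with the sections near its section.

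\begin{lemma}\label{clean}
Let $V$ be harmonic on an open set $O$ and tame at each point of a compact set $K\subset O$. There are $\delta>0$ and a neighborhood $O'$ of $K$ with the following properties.
\begin{itemize}
\item Each section $f$ of $\I_V$ over a subset of $O'$ with $|f-f_V|\le\delta$ determines a map $\Phi(f)$ on that subset. One has $\Phi(f_V)=V$, $|\Phi(f)|=|f|$ and $d(\Phi(f),\Phi(f'))=|f-f'|$. If $f$ is Lipschitz or harmonic, then so is $\Phi(f)$.
\item If $u$ is harmonic on $O$ and $d(u,V)\le\delta$, then $u$ is tame on $O'$. It equals $\Phi(f)$ there for a harmonic section $f$.
\end{itemize}
\end{lemma}

\noindent\emph{Proof.} The proof has two steps.

\step1 We claim that there is $\delta_1>0$ such that a harmonic map $u$ near the closed unit ball with $d(u,\iota(x_1))\le\delta_1$ sends $B_{1/2}$ into the line $\iota$.

Let the line consist of legs 1 and 2. Put $g=u_1-u_2$ and $w=u_3+u_4$. The function $w$ is harmonic where it is positive, so it is subharmonic. So are $w-g=b_1\circ u$ and $w+g=b_2\circ u$. Set $r_j=\frac12+2^{-j-1}$, let $m_j$ be the supremum of $w$ on $B_{r_j}$, and let $h_j$ be the harmonic function on $B_{r_j}$ with the boundary values of $g$. The maximum principle gives
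\[
|g-h_j|\le m_j\ \text{ on }B_{r_j},\qquad |h_{j+1}-h_j|\le m_j\ \text{ on }B_{r_{j+1}},\qquad |h_0-x_1|\le\delta_1 .
\]
We have $m_0\le\delta_1$. Suppose that $m_i\le2^{-(n+1)i}\delta_1$ for all $i\le j$. On the ball of radius $\frac12(r_j+r_{j+1})$, the gradient estimate for harmonic functions gives
\[
|d(h_j-x_1)|\le C\Bigl(\delta_1+\sum_{i<j}2^im_i\Bigr)\le\tfrac12 .
\]
Where $w>0$ we have $g=0$, hence $|h_j|\le m_j$. This set therefore has measure at most $Cm_j$ in that ball. The mean value inequality on balls of radius $2^{-j-3}$ gives $m_{j+1}\le C2^{nj}m_j^2$. For small $\delta_1$ this continues the induction. Thus $w=0$ on $B_{1/2}$.

\step2 Cover $K$ by finitely many balls $D_a$ with $V=\iota_a\circ h_a$ on the concentric ball $4D_a$. Choose them so that one of two things holds. Either $h_a$ has no zeros on the closure of $4D_a$, or $h_a$ vanishes at the center and, after rescaling $4D_a$ to unit size, is $\delta_1/2$ close in $C^1$ to a linear function of unit slope. Let $O'$ be the union of the $D_a$.

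Define $\Phi(f)=\iota_a\circ f$ on $D_a$, using the trivialization in which $f_V=h_a$. The definitions agree at $x\in D_a\cap D_b$ when $|V(x)|>\delta$, since both give the point at distance $|f(x)|$ on the leg containing $V(x)$. If $|V(x)|\le\delta$ and $\delta$ is small, then $h_a$ changes sign in $2D_a\cap2D_b$. The two lines then coincide, up to the sign that relates $h_a$ to $h_b$, and the definitions agree again. This proves the first bullet.

For small $\delta$, the map $u$ in the second bullet equals $\iota_a\circ h$ on $2D_a$. This is clear for the first kind of ball and follows from Step 1 for the second. The function $h$ is harmonic and $|h-h_a|\le\delta$, so $h$ and $dh$ have no common zero in $D_a$. \qed

\section{The Two Symmetric Models}\label{models}

Write $\R^n=\mathbb C\times\R^{n-2}$ with coordinates $(z,t)$. The \emph{edge model} $E$ sends the three sectors where $\re z^{3/2}\ne0$ to three different legs, with $|E|=|\re z^{3/2}|$.

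The cones on the faces of a regular tetrahedron centered at the origin divide $\R^3$ into four congruent cells. Let $\psi>0$ be the first Dirichlet eigenfunction of the spherical triangle cut out by a cell, with eigenvalue $\alpha(\alpha+1)$. The \emph{tetrahedral model} $T$ sends the four cells to the four legs, with $|T|=|x|^\alpha\psi(x/|x|)$ on each.

A \emph{copy} of a model $V$ is a map $cV\circ g$ followed by a permutation of the legs, where $c>0$ and $g$ is a Euclidean isometry. An \emph{infinitesimal variation} of $V$ is a section $cf_V+Xf_V$, where $c\in\R$ and $X$ is a Killing field. The two lemmas below are proved in Section~\ref{symm}.

\begin{lemma}\label{basic}
The maps $E$ and $T$ are harmonic. The set $Z(E)$ is the axis $z=0$, and $Z(T)$ is the union of the four rays through the vertices. One has $\frac32<\alpha<2$. If $s$ is the distance along one of the rays and $z$ is a suitable normal coordinate, then for some $c_T>0$,
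\begin{equation}\label{ray}
d\bigl(T,\ c_T\,s^{\alpha-3/2}E(z)\bigr)\le C s^{\alpha-3}|z|^3\qquad\text{where }|z|\le s/2 .
\end{equation}
\end{lemma}

Set $(\gamma,\gamma_+)=(\frac32,\frac52)$ when $V=E$, and $(\gamma,\gamma_+)=(\alpha,2)$ when $V=T$. Fix $\gamma'\in(\gamma,\gamma_+)$.

\begin{lemma}\label{linear}
Let $V$ be $E$ or $T$, and let $w$ be a harmonic section of $\I_V$ on $B_1-Z(V)$ with $|w|\le1$. There is an infinitesimal variation $w_0$ of $V$, with $|c|+|X|\le C$, such that the root mean square of $w-w_0$ on $B_\rho$ is at most $C\rho^{\gamma_+}$ for all $\rho\le\frac12$.
\end{lemma}

\section{The Singular Set of a Map Near a Model}\label{reg}

\begin{proposition}\label{stable}
Let $V$ be $E$ or $T$, let $K$ be a compact subset of an open set $O$, and let $\eta>0$. There is $\delta>0$ such that the following holds near $K$ for every harmonic $u:O\to Y$ with $d(u,V)\le\delta$.
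\begin{itemize}
\item The set $Z(u)$ is the image of $Z(V)$ under an embedding. On the axis, or on each closed ray, this embedding is $C^1$ and is $\eta$-close to the inclusion in the $C^1$ norm.
\item The bundle $\I_u$ has monodromy $-1$ around $Z(u)$, and $f_u$ obeys \eqref{nondeg} except at the vertex. For $j=0,1,2$ one has $|\nabla^jf_u|\le C\operatorname{dist}(\cdot,Z(u))^{3/2-j}$.
\item If $V=T$ and $p$ is the vertex of $Z(u)$, then $d(u,T_p)=O(|x-p|^{\gamma'})$ for a copy $T_p$ of $T$ with vertex $p$.
\end{itemize}
\end{proposition}

The proof iterates the next lemma.

\begin{lemma}\label{decay}
There are $\theta\in(0,\frac14)$, $\delta_0>0$ and $C$ with the following property. If $u$ is harmonic on $B_1$ and $d(u,V)\le\delta\le\delta_0$, then there is a copy $V'=cV\circ g$ with $|c-1|+|g-\mathrm{id}|\le C\delta$ and $d(u,V')\le(\theta/2)^{\gamma'}\delta$ on $B_\theta$.
\end{lemma}

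\noindent\emph{Proof of Lemma~\ref{decay}.}
Consider harmonic maps $u_j$ with $d(u_j,V)\le\delta_j\to0$. By Lemma~\ref{clean}, $u_j=\Phi(f_j)$ on any given compact subset of $B_1-Z(V)$ when $j$ is large. A subsequence of $(f_j-f_V)/\delta_j$ converges on such subsets to a harmonic section $w$ with $|w|\le1$.

Take $w_0$ from Lemma~\ref{linear}, and let $V_j$ be the copy obtained by following this variation for time $\delta_j$. Since $V$ is Lipschitz, the functions $d(u_j,V_j)/\delta_j$ are uniformly bounded on $B_1$. They converge to $|w-w_0|$ off $Z(V)$, and they are subharmonic by Lemma~\ref{sub}. Dominated convergence and the mean value inequality on $B_{2\theta}$ give
\[
\limsup_j\ \sup_{B_\theta}\ d(u_j,V_j)/\delta_j\le C\theta^{\gamma_+},
\]
with $C$ independent of $\theta$ and of the sequence. Fix $\theta$ with $C\theta^{\gamma_+}<(\theta/2)^{\gamma'}$. Then no sequence of counterexamples with $\delta_j\to0$ exists. \qed

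\medskip
\noindent\emph{Proof of Proposition~\ref{stable}.}
Lemma~\ref{clean} deals with the part of $K$ outside any fixed neighborhood of $Z(V)$. The rest takes three steps.

\step1 Let $q$ be a point of the axis if $V=E$, and the vertex if $V=T$. Rescale so that $B_1(q)\subset O$, and apply Lemma~\ref{decay}. Choose a new center as follows. For $T$ it is the vertex of $V'$. For $E$ it is the point where the axis of $V'$ meets the plane $t=t(q)$. This center is within $C\delta$ of $q$, so the ball of radius $\theta/2$ about it lies in $B_\theta(q)$. Rescale that ball to unit size and repeat, always with the same plane.

Put $\rho_k=(\theta/2)^k$. At the $k$th stage the rescaled error is at most $2\delta\rho_k^{\gamma'-\gamma}$. The factor 2 covers the product of the constants $c$, which converges. The angles and the constant $c$ then change by at most $C\delta\rho_k^{\gamma'-\gamma}$, and the center moves by at most $\rho_k$ times that amount. These changes are summable. The centers thus converge to a point $p$, and the copies converge to a copy $V_p$ whose parameters are within $C\delta$ of those of $V$. Summing the changes after stage $k$ gives
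\begin{equation}\label{expand}
d(u,V_p)\le C\delta\,|x-p|^{\gamma'}\qquad\text{on }B_{1/2}(q).
\end{equation}
In particular $u=O(|x-p|^\gamma)$, so $u$ is not tame at $p$.

\step2 Let $V=E$. Let $x\neq p$ lie in the plane $t=t(q)$, with $r=|x-p|\le\frac18$. The axis of $E_p$ is nearly perpendicular to this plane. After rescaling by $r$, the error in \eqref{expand} is at most $C\delta r^{\gamma'-\gamma}$. Lemma~\ref{clean} shows that $u$ is tame at $x$. So $p$ is the only point of $Z(u)$ in the plane near $q$, and $Z(u)$ is a graph over the axis.

Let $p$ and $p'$ be two points of this graph, at distance $r$. Rescale $B_{2r}(p)$ by $r$. By \eqref{expand}, the copies $E_p$ and $E_{p'}$ become $C\delta r^{\gamma'-\gamma}$ close in the supremum norm. The copies with $c\in[\frac12,2]$ whose axes meet the closed unit ball form a compact family, and a copy determines its axis, its walls and its constant $c$. So these data for the two rescaled copies approach each other as $r\to0$. It follows that $Z(u)$ is $C^1$, that it is tangent at $p$ to the axis of $E_p$, and that $E_p$ depends continuously on $p$. The $C^1$ norm of the graph is at most $C\delta$.

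Now let $x$ be near $Z(u)$, let $p$ be the nearest point of $Z(u)$, and put $r=|x-p|$. Lemma~\ref{clean} identifies $\I_u$ with the bundle of $E_p$ near the normal circle through $x$. Interior estimates for harmonic functions give $|\nabla^j(f_u-f_{E_p})|\le C\delta r^{\gamma'-j}$ at $x$. This proves the second bullet for $E$.

\step3 Let $V=T$. By \eqref{ray}, on a ball of radius $\epsilon s$ centered on a ray at distance $s$ from the vertex, $T$ rescales to a map that is as close to a copy of $E$ as we like if $\epsilon$ is small. Fix $\epsilon$ and then take $\delta$ small. Step 2 now applies along the rays of $T$ at any fixed distance from the vertex.

Close to $p$, use \eqref{expand} at each scale $r$, where the rescaled error is at most $C\delta r^{\gamma'-\alpha}$. Step 2 applies near the four rays of $T_p$, and Lemma~\ref{clean} applies away from them. Thus $Z(u)$ consists of $p$ and four arcs, which are graphs of small slope over those rays. The slopes tend to zero at $p$, because $\epsilon$ can be taken to zero as $r\to0$. The derivative bounds of Step 2 acquire the bounded factor $|x-p|^{\alpha-3/2}$. The third bullet is \eqref{expand}. \qed

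\section{From a Neighborhood to All of $\R^n$}

Let $\Omega_1\Subset\Omega_2\Subset\Omega_3$ be bounded open subsets of $\R^n$ with smooth boundaries and connected complements. Put $X=\R^n-\overline\Omega_1$.

\begin{proposition}\label{runge}
Let $u_0$ be a harmonic map on a neighborhood of $\overline\Omega_3$ that is tame on $\overline\Omega_3-\Omega_1$. Suppose that its line bundle there extends to a line bundle $\I$ on $\overline X$. For every small $\delta>0$ there exist
\begin{itemize}
\item a harmonic map $u$ on $\Omega_2$ with $d(u,u_0)\le\delta$, and
\item a harmonic section $f$ of $\I$ on $X$ with polynomial growth,
\end{itemize}
such that $u=\Phi(f)$ on $\Omega_2\cap X$.
\end{proposition}

\noindent\emph{Proof.} Write $f_0$ for $f_{u_0}$. The proof has four steps.

\step1 Since $n\ge3$, the Sobolev inequality applied to the norm of a section shows that the Dirichlet energy is coercive on compactly supported sections of $\I$ over $X$. Hence the Dirichlet problem on $X$, with smooth boundary values and a compactly supported $L^2$ source, has a unique solution of finite energy that decays at infinity. Outside a large ball this solution is an ordinary harmonic function, and it is $O(|x|^{2-n})$.

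If $v$ is a decaying harmonic section, then $|v|$ is subharmonic. Comparison with the capacitary potential of $\overline\Omega_1$ gives a constant $\kappa<1$ with
\begin{equation}\label{kappa}
\sup_{\partial\Omega_2}|v|\le\kappa\sup_{\partial\Omega_1}|v| .
\end{equation}

For a harmonic polynomial $P$, cut $P$ off to the outside of a large ball and correct the result by a decaying solution. This gives a harmonic section $H_P=P+O(|x|^{2-n})$ that vanishes on $\partial\Omega_1$.

\step2 Let $F_0$ be the decaying harmonic section equal to $f_0$ on $\partial\Omega_1$. We claim that $G=f_0-F_0$ is in the closure of $\{H_P\}$ in $L^2(\Omega_3\cap X)$.

Let $g\in L^2(\Omega_3\cap X)$ be orthogonal to every $H_P$. Let $v$ be the decaying solution of $-\Delta v=g$ that vanishes on $\partial\Omega_1$. Green's formula gives
\[
0=\int gH_P=\lim_{\rho\to\infty}\int_{|x|=\rho}(v\,\partial_rP-P\,\partial_rv).
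\]
As $P$ varies, the right side gives nonzero multiples of all the coefficients in the spherical harmonic expansion of $v$ at infinity. So $v$ vanishes near infinity. By unique continuation it vanishes on the connected set $\R^n-\overline\Omega_3$, and so has zero Cauchy data on $\partial\Omega_3$. The section $G$ is harmonic, and both $G$ and $v$ vanish on $\partial\Omega_1$. Green's formula now gives $\int gG=0$, which proves the claim.

By interior estimates we can therefore choose $F=F_0+H_P$ with
\begin{equation}\label{F}
F=f_0\ \text{ on }\partial\Omega_1,\qquad |F-f_0|\le(1-\kappa)\delta\ \text{ on }\partial\Omega_2 .
\end{equation}

\step3 Take $\delta$ so small that Lemma~\ref{clean} applies to $u_0$ both with $K=\overline\Omega_2-\Omega_1$ and with $K=\partial\Omega_1$, $O=\Omega_2$. Let $\varphi$ be a Lipschitz section over $\partial\Omega_2$ with $|\varphi-f_0|\le\delta$. Let $u_\varphi$ be the harmonic map on $\Omega_2$ with boundary values $\Phi(\varphi)$. Lemma~\ref{sub} gives
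\begin{equation}\label{nonexp}
d(u_\varphi,u_0)\le\delta,\qquad d(u_\varphi,u_{\varphi'})\le\sup|\varphi-\varphi'| .
\end{equation}
By Lemma~\ref{clean}, $u_\varphi=\Phi(f_\varphi)$ near $\partial\Omega_1$ for a harmonic section $f_\varphi$. Let $v_\varphi$ be the decaying harmonic section on $X$ with boundary values $f_\varphi-f_0$. Define
\[
S\varphi=(F+v_\varphi)|_{\partial\Omega_2}.
\]
It follows from \eqref{kappa}, \eqref{F} and \eqref{nonexp} that
\[
|S\varphi-f_0|\le(1-\kappa)\delta+\kappa\delta=\delta,\qquad \sup|S\varphi-S\varphi'|\le\kappa\sup|\varphi-\varphi'| .
\]
Interior estimates bound the Lipschitz constant of $S\varphi$ independently of $\varphi$. The sections that obey this bound and $|\varphi-f_0|\le\delta$ form a nonempty complete metric space for the supremum norm. So $S$ has a fixed point $\varphi$.

\step4 Put $u=u_\varphi$ and $f=F+v_\varphi$. The section $f$ equals $f_\varphi$ on $\partial\Omega_1$ and $\varphi$ on $\partial\Omega_2$. By the maximum principle, $|f-f_0|\le\delta$ on $\Omega_2\cap X$. Thus $\Phi(f)$ is a harmonic map there with the same boundary values as $u$. Lemma~\ref{sub} gives $u=\Phi(f)$. \qed

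\section{Proof of Theorems \ref{main} and \ref{graph}}

If $\Sigma$ is a graph, first isotope it so that its edges are smooth and so that it agrees near each vertex with the singular set of a copy of $T$. Fix a threefold structure along $\Sigma$, away from the vertices, whose line bundle extends to $\R^n-\Sigma$. Near the vertices its walls are to be those of $T$. Such a structure exists by hypothesis for Theorem~\ref{main}, and by Lemma~\ref{top} for Theorem~\ref{graph}.

Dilate $\Sigma$ by a large factor $\Lambda$, and let $N_r$ be the $r$-neighborhood of the result. For $j=1,\dots,4$, choose open sets $\Omega_j$ with smooth boundaries and connected complements such that $N_j\subset\Omega_j\Subset N_{j+1/2}$. Since $\Sigma$ has codimension 2, we can fix $R\ge10$ so that, for all large $\Lambda$, the set $N_5$ fills at most half the volume of any ball of radius $R$. The argument has three parts.

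\medskip\noindent\emph{Part 1:} This part defines an approximate solution $U$ on $N_5$. Along an edge, label three legs of $Y$ by the three sectors between the walls, and keep the fourth as a spare. Near a vertex, label the four legs by the four cells of $T$. This defines a flat $Y$-bundle over $N_5$.

If there are no vertices, set $U=E(z)$ in tubular coordinates. Otherwise fix $L$ with $1\ll L\ll\Lambda$, put $A=c_TL^{\alpha-3/2}$, and let $s$ be the distance along an edge from a vertex. Set $U=T$ where $s\le L$, and $U=AE(z)$ where $s\ge2L$. In between, send each sector to its leg with
\[
|U|=(1-\chi(s/L))\,|T|+\chi(s/L)\,A|E| .
\]
Here $\chi$ is a smooth function that rises from 0 to 1 on $[1,2]$.

Consider $U$ on $N_5\cap B_R(x)$. Where $s$ is large and at most $3L$, estimate \eqref{ray} shows that $U$ is within $Cs^{\alpha-5/2}$ of a copy of $E$. Farther out it is within $CA/\Lambda$ of a copy of $E$, with $A=1$ if there are no vertices. All these copies have $c\ge\min(1,c_T)$. Two conclusions follow.
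\begin{itemize}
\item[(a)] Given $\epsilon>0$, take $L$ large and then $\Lambda$ large. Then for each $x\in N_5$ there is a copy $V_x$ of $E$ or $T$ with $d(U,V_x)\le\epsilon$ on $N_5\cap B_R(x)$.
\item[(b)] Given $\eta\in(0,\frac12)$, there is $\delta>0$, independent of large $L$ and $\Lambda$, with the following property. A harmonic map on $N_4$ that is within $\delta$ of $U$ obeys the conclusions of Proposition~\ref{stable} throughout $N_{7/2}$. The same holds with $N_2$ and $N_{3/2}$ in place of $N_4$ and $N_{7/2}$.
\end{itemize}
For (b), compare with copies of $E$ beyond a fixed distance from the vertices, and with $T$ within that distance.

\medskip\noindent\emph{Part 2:} Let $u_0$ be the harmonic map on $\Omega_4$ with the boundary values of $U$, and let $M=\sup d(u_0,U)$. Fix $x\in\Omega_4$. The positive part of $d(u_0,V_x)-\epsilon$ is subharmonic on $\Omega_4\cap B_R(x)$, is at most $M$, and vanishes on $\partial\Omega_4\cap B_R(x)$. Its extension by zero is subharmonic on $B_R(x)$, so its value at $x$ is at most $M/2$. Hence $M\le2\epsilon+M/2$, and $M\le4\epsilon$.

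Take $4\epsilon\le\delta/2$. By (b), $u_0$ is tame on $\overline\Omega_3-\Omega_1$. Its zero set there is a small $C^1$ perturbation of the walls, by Lemma~\ref{clean}. The first Stiefel--Whitney class of $\I_{u_0}$ is dual to this zero set. So $\I_{u_0}$ is isomorphic there to the bundle of the threefold structure, and it extends over $\R^n-\Omega_1$.

\medskip\noindent\emph{Part 3:} Proposition~\ref{runge} gives a harmonic map $u$ on $\Omega_2$ within $\delta/2$ of $u_0$, and a section $f$ of polynomial growth outside $\overline\Omega_1$, with $u=\Phi(f)$ on the overlap. Since $d(u,U)\le\delta$, statement (b) applies to $u$. Let $Z$ be the part of $Z(u)$ in $N_{3/2}$; it lies in $N_{1/2}$. The section $f_u$ on $N_{3/2}-Z$ agrees up to sign with $f$ outside $\overline\Omega_1$. Together they define a line bundle on $\R^n-Z$ and a harmonic section of it.

Proposition~\ref{stable} gives the remaining conditions of Definition~\ref{def}, the nondegeneracy, and the behavior at the vertices. It also shows that $Z$ is locally $C^1$ close to the dilated $\Sigma$, edge by edge, and that it has one vertex near each vertex of $\Sigma$. So $Z$ is isotopic to $\Sigma$. Undoing the dilation and taking $\eta$ small makes $Z$ as $C^1$ close to $\Sigma$ as we like.

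For real analyticity we use a theorem of Krummel \cite{K}. If a two-valued $C^{1,\mu}$ harmonic function has frequency $\frac32$ at all points of its singular set near a given one, then that set is a real analytic submanifold there. The function $\pm f$ is $C^{1,1/2}$ by Proposition~\ref{stable}, and \eqref{nondeg} says that its frequency is $\frac32$ along the edges of $Z$. \qed

\part{Symmetry of the Models and the Line Bundle}

\section{Order--3 Rotations and the Regular Tetrahedron}\label{symm}

\noindent\emph{Proof of Lemma~\ref{basic}.}
The triangle cut out by a cell has angles $2\pi/3$. It lies properly inside a lune of that angle, whose first Dirichlet eigenfunction has degree $\frac32$. Its inscribed cap has radius $\arccos(1/\sqrt3)$. This cap is a nodal domain of the zonal harmonic of degree 2. Strict domain monotonicity gives $\frac32<\alpha<2$.

The reflection in a wall exchanges the two adjacent cells. So $T$ is a harmonic function with values in a line near any point of an open wall, and its gradient there is nonzero by Hopf's lemma. In polar coordinates $(\rho,\phi)$ at a corner of the triangle, separation of variables gives
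\[
\psi=c\,\rho^{3/2}\,|\cos(3\phi/2)|+O(\rho^3),\qquad |d\psi|=O(\rho^{1/2}),
\]
with $c>0$ because $\psi>0$. This gives \eqref{ray} and shows that $T$ is Lipschitz.

Let $V$ be $E$ or $T$, and let $u$ be the harmonic map on a ball with the boundary values of $V$. The bounded function $d(u,V)$ is subharmonic away from the axis or the rays. These have zero capacity, so it is subharmonic everywhere, and therefore zero. Thus $V$ is harmonic. It is not tame on the axis or the rays, where it vanishes to order greater than 1. \qed

\medskip
\noindent\emph{Proof of Lemma~\ref{linear}.}
A logarithmic cutoff around $Z(V)$ shows that $w$ has locally finite energy, and that it is locally a limit in energy of sections supported away from $Z(V)$. We can therefore expand $w$ in the finite energy eigensections of the Laplacian on the unit sphere. Since $w$ is bounded and harmonic, the result is a sum of homogeneous harmonic sections of positive degree that are orthogonal on each sphere. Let $w_0$ be the sum of the terms of degree less than $\gamma_+$. Orthogonality gives the stated bounds. It remains to show that every eigensection of degree less than $\gamma_+$ is an infinitesimal variation.

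\step1 Let $V=E$. Separation of variables shows that the homogeneous sections are sums of terms $\re\bigl(z^mq(|z|^2,t)\bigr)$, with $m\in\{\frac12,\frac32,\dots\}$ and $q$ a complex polynomial. Those of degree less than $\frac52$ are spanned by
\[
\re(az^{1/2}),\qquad \re\bigl((b\cdot t)z^{1/2}\bigr),\qquad \re(cz^{3/2}),
\]
with $a,c\in\mathbb C$ and $b\in\mathbb C^{n-2}$. The first two kinds are the ones excluded by the order 3 rotation in \cite{TW2}. They arise by translating and by tilting the axis. The third arises by rotating about the axis and by changing the constant factor.

\step2 Let $V=T$. The three translations give eigensections of degree $\alpha-1$. The three rotations and $f_T$ itself give eigensections of degree $\alpha$. These seven have finite energy. They are linearly independent because no one-parameter group of motions preserves $Z(T)$.

Put the vertices at $(1,1,1)$, $(1,-1,-1)$, $(-1,1,-1)$ and $(-1,-1,1)$. The mirror planes $x_1=\pm x_2$ contain all four. They cut the sphere into four lunes of angle $\pi/2$, and $\I_T$ is trivial on the interior of each. The Neumann problem on such a lune has exactly two eigenfunctions of degree less than 2, namely $1$ and $x_3$. By the min-max principle, the space of eigensections of degree less than 2 has dimension at most eight.

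Suppose that the dimension is eight. Let the symmetry group $S_4$ of the tetrahedron act on sections so that $f_T$ is invariant. The seven sections span an invariant subspace. Its orthogonal complement is spanned by an eigensection $w'$ that transforms by the trivial character or by the sign character.

In the first case, $w'$, $f_T$ and $\partial f_T/\partial x_3$ are all invariant under the reflections in the two planes. Sections with this invariance are determined by their restrictions to one lune. So at most two independent ones have degree less than 2, which is a contradiction.

In the second case, $w'$ vanishes on the medians of all four faces. The medians cut the sphere into twelve triangles, each contained in a lune of angle $\pi/3$. So $w'$ has degree at least 3, which is again a contradiction. The dimension is therefore seven. \qed

\section{Threefold Structures and Monodromy}

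\begin{lemma}\label{top}
Let $\Sigma\subset\R^n$ be a closed submanifold of codimension 2.
\begin{itemize}
\item If $\Sigma$ bounds a compact embedded hypersurface, and in particular if $\Sigma$ is orientable, then it is admissible.
\item If $\Sigma$ is the singular set of a $\Z/2$ harmonic 1-form with the leading term in \eqref{nondeg}, for any Riemannian metric, then it is admissible.
\end{itemize}
Let instead $\Sigma\subset\R^3$ be a 4-valent graph with smooth edges that agrees near each vertex with the singular set of a copy of $T$.
\begin{itemize}
\item The walls of these copies extend to a threefold structure along the edges whose line bundle extends to $\R^3-\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
The first Stiefel--Whitney class of the bundle of a threefold structure is dual to its walls, since $\re z^{3/2}$ vanishes transversally there.

An orientable $\Sigma$ bounds a Seifert hypersurface. Given any hypersurface $S$ with boundary $\Sigma$, take the three rays to be the inward direction of $S$ and its rotations by $\pm2\pi/3$. The last two walls bound the sector between them. So the class is dual to $S$, and it extends to $\R^n-\Sigma$. This proves the first bullet.

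For the second, the leading term $c\re z^{3/2}$ defines a threefold structure for the given metric, and this deforms to one for the Euclidean metric. A nowhere zero 1-form with values in a line bundle spans a line subbundle of $T^*\R^n$ isomorphic to that bundle. On the boundary of a thin tube, the given form and $d\re z^{3/2}$ span nearby lines. So their line bundles are isomorphic, and that of the given form is defined on all of $\R^n-\Sigma$.

For the third, $\Sigma$ is a mod 2 cycle. By Alexander duality there is a line bundle $\I$ on $\R^3-\Sigma$ with monodromy $-1$ around each edge; compare \cite[Lemma 3.1]{TW2}. Choose any threefold structure that extends the given walls, and let $\I_0$ be its bundle. The bundle $\I\otimes\I_0$ has trivial monodromy around the edges, so it is pulled back from a class in $H^1(\Sigma;\Z/2)$. Represent this class by a cochain on the edges, counting a circle component as one edge. Along each edge where the cochain is nonzero, insert an extra rotation of the walls by $2\pi/3$. The walls at the two ends are unchanged, while a path running beside the edge crosses one more or one fewer wall. The new bundle $\I_0$ is therefore isomorphic to $\I$ near $\Sigma$.
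\end{proof}

\end{document}
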